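\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prp}{Proposition}[section]
\newtheorem{ass}{Assumption}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{ex}{Example}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rounding on Recurrent Graphs]{Rounding of First-Order Phase Transitions on Recurrent Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which property of a graph allows weak quenched disorder to remove first-order phase transitions, as it does on $\Z^2$ by the theorem of Aizenman and Wehr. We show that on statistically homogeneous graphs, recurrence of the random walk is enough. The main result is an inequality for general spin systems with bounded interactions on an arbitrary finite graph, at any temperature. It bounds the difference between the disorder-averaged order parameters of two approximate equilibria by a negative power of the Green function. It follows that the random field Ising model has a unique Gibbs state on every recurrent unimodular random graph of finite expected degree, including the uniform infinite planar triangulation. It also follows that rounding occurs uniformly over bounded-degree graphs with an excluded minor, at a logarithmic rate in the planar case. Two examples mark the scope of the result. One is a recurrent unimodular graph on which the Imry--Ma comparison of surface and volume predicts order, although there is none. The other shows that recurrence does not suffice without homogeneity.
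\end{abstract}

\maketitle

\section{Introduction}

We consider systems of interacting spins on a graph, each spin being exposed to its own random field. Without the fields, such a system may have several phases, so that a small change in a parameter or in the boundary condition moves a positive fraction of all spins. Examples are a ferromagnet at low temperature and a population playing a coordination game on a network.

Imry and Ma (1975) predicted that arbitrarily weak random fields destroy this coexistence in two dimensions. Changing the phase in a region $A$ costs energy of order $|\partial A|$, the fields in $A$ sum to a quantity of order $|A|^{1/2}$, and for a square the two are comparable. Aizenman and Wehr (1990) proved the prediction for general spin systems on $\Z^2$.

For the other classical obstruction to order in two dimensions, the Mermin--Wagner theorem, the relevant property of $\Z^2$ has long been identified: continuous symmetries are not broken on any graph on which the random walk is recurrent. It is natural to ask whether recurrence also explains the theorem of Aizenman and Wehr. To our knowledge this has not been decided, even for the Ising model. The existing proofs work with regions that satisfy $|\partial A|\le C|A|^{1/2}$ at arbitrarily large scales, and a recurrent graph need not have any.

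\subsection{Contribution}

We answer the question affirmatively for graphs that are statistically homogeneous, and negatively without that qualification.

The main result, Theorem \ref{thm:main}, holds on every finite graph and involves no assumption on volume growth, isoperimetry, symmetry or monotonicity. Take two states whose free energies are close to optimal, and consider the vertices at which the Green function is at least $R$. Their contribution to the mean absolute difference between the averaged order parameters of the two states is $O(R^{-1/4})$.

We deduce that first-order transitions are rounded along every sequence of graphs with bounded average degree and a recurrent local limit, and we give a rate for planar graphs. On infinite graphs we obtain the conclusion of Aizenman and Wehr for every recurrent unimodular random graph of finite expected degree.

The proof does not use the central limit theorem for a free energy difference on which the classical argument rests. Instead we add to the disorder a small auxiliary field, built as a martingale over the frequency bands of the Green function, and estimate its effect on the expected free energy from above and from below.

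\subsection*{Organization}

Section \ref{sec:setup} describes the model. Section \ref{sec:finite} gives the results for finite graphs. Section \ref{sec:infinite} treats infinite graphs and the role of the assumptions. All proofs are in the appendix.

\subsection*{Literature}

\textbf{The lattice.} The random field Ising model orders on $\Z^d$ for $d\ge3$ (Imbrie, 1985; Bricmont and Kupiainen, 1988; Ding and Zhuang, 2024). For $d=2$, uniqueness was made quantitative by Chatterjee (2018) and Aizenman and Peled (2019), and exponential decay was proved by Ding and Xia (2021) and Aizenman, Harel and Peled (2020). These four papers use the monotonicity of the Ising model.

\textbf{General spin systems.} Dario, Harel and Peled (2024) bound the influence of the boundary on spatial averages over a square of side $\ell$ by $C(\log\log\ell)^{-1/4}$, with high probability. Jahnel, Kamecke and K\"ulske (2026) apply the method of Aizenman and Wehr to the Widom--Rowlinson model. Su (2026) gives an abstract version of the method for nested partitions and applies it to planar optimization problems; a boundary effect of square-root order is the hypothesis there. These are the results closest to ours.

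\textbf{Recurrence.} The Mermin--Wagner theorem on recurrent graphs is due to Cassi (1992) and Merkl and Wagner (1994). Our applications use the recurrence theorems of Benjamini and Schramm (2001), Gurel-Gurevich and Nachmias (2013) and Lee (2021).

\textbf{Techniques.} Lemma \ref{lem:patch} is a form of the decoupling bound of Aizenman and Wehr. The smoothness estimate behind Lemma \ref{lem:smooth} goes back to Schwartz and Soffer (1985); see also Chatterjee (2018). That an interface can collect gains from many scales, while its cost grows more slowly, is familiar from random matching (Ajtai, Koml\'os and Tusn\'ady, 1984) and from Ding and Wirth (2023). The inverse Laplacian of the noise serves as a test function in Ambrosio, Stra and Trevisan (2019). The new step here is the construction in Lemma \ref{lem:field}.

\section{Problem Description}\label{sec:setup}

Let $G=(V,E)$ be a finite graph, possibly disconnected and with multiple edges. We write $n=|V|$ and $D=1+|E|/n$. For $A\subset V$, $\partial A$ denotes the set of edges with exactly one endpoint in $A$.

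\subsection{The Spin System}

The spin $\sigma_v$ takes values in a probability space $(\mathcal S_v,\kappa_v)$, and $\kappa$ is the product measure. Given fields $h\in\R^V$, the energy is
\[
H_h(\sigma)=\sum_{xy\in E}U_{xy}(\sigma_x,\sigma_y)-\sum_{v\in V}h_v\phi_v(\sigma).
\]

\begin{ass}\label{ass:int}\textbf{(Bounded Interactions)} The functions $U_{xy}$ and $\phi_v$ are measurable, with $|U_{xy}|\le J$ and $|\phi_v|\le1$. The observable $\phi_v$ depends only on the spins at $v$ and at its neighbors.
\end{ass}

For an inverse temperature $\beta\in(0,\infty)$ and a probability measure $\nu$ on configurations, let
\[
P(h)=\frac1\beta\log\int e^{-\beta H_h}\,d\kappa,\qquad
F_h(\nu)=-\nu(H_h)-\frac1\beta\,\mathrm{Ent}(\nu\,|\,\kappa),
\]
where $\mathrm{Ent}$ is relative entropy. By the variational principle, $F_h(\nu)\le P(h)$, with equality for the Gibbs measure. We also allow $\beta=\infty$, in which case $P(h)=\sup_\sigma(-H_h(\sigma))$ and the entropy term is omitted.

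\subsection{Disorder and Approximate Equilibria}

\begin{ass}\label{ass:dis}\textbf{(Disorder)} The fields $h_v$ are independent and satisfy $\E|h_v|\le b$. Each has an absolutely continuous density $\varrho_v$ with Fisher information $\int(\varrho_v')^2/\varrho_v\le\eps^{-2}$.
\end{ass}

The leading case is that of Gaussian fields with standard deviation $\eps$ and bounded means. The interaction and the disorder enter our constants only through
\[
K=1+(J+b)/\eps .
\]

\begin{dfn} A \emph{$\delta$-equilibrium} is a random probability measure $\nu$ on configurations, which may depend on $h$, such that $\E[P(h)-F_h(\nu)]\le\delta n$.
\end{dfn}

If $\nu$ is the Gibbs measure of a perturbed energy $H_h+\Psi$, the variational principle gives
\begin{equation}\label{eq:perturb}
P(h)-F_h(\nu)\le2\|\Psi\|_\infty .
\end{equation}
Since $F_h$ is concave, the bound extends to mixtures of such measures. The definition therefore covers small changes of parameters, as well as arbitrary boundary conditions on a small boundary.

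Given two $\delta$-equilibria $\nu$ and $\nu'$, the quantity of interest is
\[
a_v=\E[\nu(\phi_v)]-\E[\nu'(\phi_v)]\in[-2,2].
\]

\subsection{The Green Function}

Let $L$ be the Laplacian, so that $u^\top Lu=\sum_{xy\in E}(u_x-u_y)^2$. For $\mu>0$ let $g_\mu(v)$ be the diagonal entry of $(L+\mu I)^{-1}$ at $v$. This is the expected time spent at $v$ by a walk that starts there, crosses each edge at rate one, and is killed at rate $\mu$. Equivalently,
\begin{equation}\label{eq:green}
\frac1{g_\mu(v)}=\inf\Big\{\sum_{xy\in E}(u_x-u_y)^2+\mu\sum_xu_x^2\;:\;u_v=1\Big\}.
\end{equation}
On an infinite, connected, locally finite graph we use \eqref{eq:green} as the definition, with $u$ finitely supported. Such a graph is recurrent if and only if $g_\mu(v)\to\infty$ as $\mu\to0$.

\subsection{Running Examples}

\begin{ex}\textbf{(Random Field Ising Model)} Here $\sigma_v\in\{-1,1\}$, $\kappa_v$ is uniform, $U_{xy}=-J\sigma_x\sigma_y$ and $\phi_v=\sigma_v$.
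\end{ex}

\begin{ex}\textbf{(Random Bond Potts Model)} Subdivide each edge $xy$ by a vertex $w$ with a trivial spin, and put $\phi_w=\mathbf 1\{\sigma_x=\sigma_y\}$. Set all other terms to zero. Then $h_w$ is the random coupling on $xy$.
\end{ex}

\begin{ex}\label{ex:game}\textbf{(Network Games)} Let $-H_h$ be the potential of a game with finitely many actions, where $\phi_v$ indicates that player $v$ adopts a technology and $h_v$ is her private benefit from adoption. The Gibbs measure is the stationary law of the logit dynamics (Blume, 1993). A first-order transition is a tipping point in the response to a uniform subsidy.
\end{ex}

\section{Rounding on Finite Graphs}\label{sec:finite}

\subsection{The Main Inequality}

\begin{thm}\label{thm:main}\textbf{(Green Function Bound)} Suppose Assumptions \ref{ass:int} and \ref{ass:dis} hold, and let $\beta\in(0,\infty]$. Let $\nu$ and $\nu'$ be $\delta$-equilibria, where $\delta>0$, and put $\mu=\delta/\eps$. Then for every $R\ge1$,
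\[
\frac1n\sum_{v:\,g_\mu(v)\ge R}|a_v|\le300\Big(\frac{K^2D}{R}\Big)^{1/4}.
\]
\end{thm}

The proof is in Appendix \ref{app:finite}. Its idea is that two different equilibria give the system a cheap way to profit from an additional field: it can follow one equilibrium on one side of an interface and the other on the other side. The profit is of first order in the added field. However, if that field is a martingale with suitably spread-out increments, its effect on the expected free energy is only of second order. We construct the field and the interface together. In suitable units the first-order profit is proportional to $R$, whereas the interface costs only $R^{1/2}$, and this forces $a_v$ to be small.

\subsection{Absence of First-Order Transitions}

\begin{dfn} A family of finite graphs is \emph{recurrent} if $D$ is bounded over the family and, for every $R$, the fraction of vertices with $g_\mu(v)<R$ tends to zero as $\mu\to0$, uniformly over the family.
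\end{dfn}

For $\beta<\infty$, let $m_v(t)$ be the disorder average of the Gibbs mean of $\phi_v$ when the constant $t$ is added to every field.

\begin{cor}\label{cor:round}\textbf{(Rounding)} Suppose Assumptions \ref{ass:int} and \ref{ass:dis} hold.

(a) For each recurrent family and each $t_0>0$ there is a function $\omega$, with $\omega(x)\to0$ as $x\to0$, such that on every graph of the family
\[
\frac1n\sum_v|m_v(t)-m_v(t')|\le\omega(|t-t'|)\qquad\text{for }|t|,|t'|\le t_0 .
\]
The function $\omega$ depends only on the family and on $J,b,\eps,t_0$. In particular, every pointwise limit of the functions $t\mapsto n^{-1}\E P(h+t\mathbf 1)$ is continuously differentiable.

(b) A sequence of graphs with bounded $D$ is a recurrent family if it converges locally, in the sense of Benjamini and Schramm, to an almost surely recurrent graph. For each $\Delta$, the simple graphs of degree at most $\Delta$ that exclude a fixed minor also form a recurrent family.
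\end{cor}

The last assertion uses the theorem of Lee (2021) that every local limit of finite graphs with uniformly bounded degrees and a fixed excluded minor is almost surely recurrent. In Example \ref{ex:game}, the corollary says that expected adoption on such networks has no jump in the large-population limit, whatever the fixed strength of the interactions.

\subsection{Planar Graphs}

\begin{thm}\label{thm:planar}\textbf{(Planar Rate)} Suppose Assumptions \ref{ass:int} and \ref{ass:dis} hold on a simple planar graph of degree at most $\Delta$. For $0<\delta\le\eps/2$, any two $\delta$-equilibria satisfy
\[
\frac1n\sum_v|a_v|\le C_\Delta K^{1/2}\big(\log(\eps/\delta)\big)^{-1/4},
\]
where $C_\Delta$ depends only on $\Delta$.
\end{thm}

For comparison with the lattice results, take a square of side $\ell$ in $\Z^2$, with finite spin spaces and single-site observables. By \eqref{eq:perturb}, every boundary condition gives a $\delta$-equilibrium with $\delta=O(1/\ell)$, even if it is chosen as a function of $h$. So the range of the spatial average of the Gibbs means, taken over all boundary conditions, has expectation $O((\log\ell)^{-1/4})$. In this setting a single logarithm replaces the iterated logarithm of Dario, Harel and Peled (2024). We do not claim that the exponent is optimal.

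\section{Rounding on Infinite Graphs}\label{sec:infinite}

\subsection{Unimodular Graphs}

A random connected, locally finite rooted graph $(G,o)$ is \emph{unimodular} if it obeys the mass transport principle
\[
\E\sum_xM(G,o,x)=\E\sum_xM(G,x,o)
\]
for every measurable $M\ge0$ that is invariant under isomorphisms (Aldous and Lyons, 2007). Cayley graphs and local limits of finite graphs are unimodular. We call an object \emph{equivariant} if it is assigned by a measurable rule that commutes with isomorphisms. Gibbs states are defined by the usual DLR equations.

\begin{thm}\label{thm:unimod}\textbf{(Recurrent Unimodular Graphs)} Let $(G,o)$ be unimodular and almost surely recurrent, with $\E\deg(o)<\infty$. Suppose that the spin system and the laws of the fields are equivariant, and that conditionally on $G$ they satisfy Assumptions \ref{ass:int} and \ref{ass:dis} with deterministic constants. Let $\beta<\infty$.

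(a) If $\nu$ and $\nu'$ are Gibbs states that are equivariant functions of $(G,h)$, then almost surely $\E[\nu(\phi_v)\,|\,G]=\E[\nu'(\phi_v)\,|\,G]$ for every $v$.

(b) The random field Ising model almost surely has a unique Gibbs state.
\end{thm}

Part (b) concerns all Gibbs states, equivariant or not. The theorem applies, for instance, to the uniform infinite planar triangulation and quadrangulation, which are recurrent by Gurel-Gurevich and Nachmias (2013).

\subsection{Role of the Assumptions}

Recurrence cannot be dropped, as $\Z^3$ shows. The next result shows that it is not a disguised form of the condition of Imry and Ma.

\begin{prp}\label{prp:sheets}\textbf{(Rounding Without Small Boundaries)} There is an infinite recurrent unimodular graph of finite expected degree in which $|\partial A|/|A|^{1/2}\to\infty$ as $|A|\to\infty$, uniformly over finite sets $A$.
\end{prp}

On this graph the surface energy of every large region dominates the typical field energy. Nevertheless Theorem \ref{thm:unimod} excludes long-range order. In the other direction, and in contrast to the Mermin--Wagner theorem, some homogeneity is necessary.

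\begin{prp}\label{prp:layers}\textbf{(Order Without Homogeneity)} There is a recurrent graph of bounded degree on which the random field Ising model, with $J=1$ and independent $N(0,\eps^2)$ fields, almost surely has more than one Gibbs state when $\eps$ is small and $\beta$ is large.
\end{prp}

\section{Conclusion}

The Green function controls the effect of quenched disorder on phase coexistence. On statistically homogeneous graphs, the rounding theorem of Aizenman and Wehr thus holds under the same condition as the theorem of Mermin and Wagner.

Our results have three limitations. We show that recurrence is sufficient, and do not claim that it is necessary. For systems without monotonicity we compare disorder averages, which is weaker than uniqueness of the Gibbs state. Finally, the proof needs disorder with finite Fisher information, so discrete fields are not covered.

\appendix

\section{Proofs for Section \ref{sec:finite}}\label{app:finite}

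The function $P$ is $1$-Lipschitz in each coordinate. We write $|\cdot|$ for the Euclidean norm and $e_v$ for the unit vectors, and we define
\[
\bar P(z)=\E[P(h+z)-P(h)],\qquad z\in\R^V .
\]
For $s\in\{-1,1\}^V$, let $\partial s$ be the set of edges $xy$ with $s_x\ne s_y$.

\begin{lem}\label{lem:patch}\textbf{(Patching)} For all $z\in\R^V$ and $s\in\{-1,1\}^V$,
\[
\bar P(z)+\bar P(-z)\ge\sum_va_vs_vz_v-2\delta n-4\sum_{xy\in\partial s}\big(J+2b+|z_x|+|z_y|\big).
\]
\end{lem}

\begin{proof}
Delete from the energy the interactions on $\partial s$ and the field terms at the endpoints of these edges. Let $P^\circ$ be the resulting analog of $P$. Each remaining term involves only spins in $\{s=1\}$ or only spins in $\{s=-1\}$. So $P^\circ$ is a function of the fields on the first set plus a function of the fields on the second. Writing $sz$ for the coordinatewise product, we get
\[
P^\circ(h+z)+P^\circ(h-z)=P^\circ(h+sz)+P^\circ(h-sz).
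\]
At each of these four arguments,
\[
|P-P^\circ|\le\sum_{xy\in\partial s}\big(J+|h_x|+|h_y|+|z_x|+|z_y|\big).
\]
The variational principle gives
\[
P(h+sz)\ge F_h(\nu)+\sum_vs_vz_v\nu(\phi_v),\qquad
P(h-sz)\ge F_h(\nu')-\sum_vs_vz_v\nu'(\phi_v).
\]
Combine these relations, subtract $2P(h)$, and take expectations.
\end{proof}

\begin{lem}\label{lem:smooth}\textbf{(Smoothness)} If $X$ is a centered Gaussian vector in $\R^V$ with covariance $\Sigma$, then for every $z$,
\[
\E\bar P(z+X)-\bar P(z)\le\frac1{2\eps}\sum_v|\Sigma e_v| .
\]
\end{lem}

\begin{proof}
Let $\varrho$ be the joint density of $h$. The bound on the Fisher information gives
\[
\big\|\sqrt{\varrho_v(\cdot-t)}-\sqrt{\varrho_v}\big\|_2\le|t|/(2\eps).
\]
Squared Hellinger distance is subadditive over product measures, so
\[
\|\varrho(\cdot-z)-\varrho\|_1\le2\big\|\sqrt{\varrho(\cdot-z)}-\sqrt\varrho\big\|_2\le|z|/\eps .
\]
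The function $P$ is differentiable almost everywhere, with $|\partial_vP|\le1$. Hence
\[
q_v(z):=\partial_v\bar P(z)=\int\partial_vP(y)\,\varrho(y-z)\,dy
\]
is Lipschitz with constant $1/\eps$.

If $\Sigma_{vv}>0$, write $X=X'+X_v\Sigma e_v/\Sigma_{vv}$, where $X'$ is independent of $X_v$. For $t\ge0$,
\[
\E[X_vq_v(z+tX)]=\E\big[X_v\big(q_v(z+tX)-q_v(z+tX')\big)\big]\le\frac t\eps|\Sigma e_v| .
\]
The same bound is trivial if $\Sigma_{vv}=0$. Sum over $v$ and integrate over $t\in[0,1]$.
\end{proof}

\begin{lem}\label{lem:field}\textbf{(Auxiliary Field)} Let $S\subset V$ be a nonempty set on which $R\le g_\mu\le2R$. Let $\eta\in\{-1,1\}^S$ and $T=3/\mu$. There are a random vector $Z\in\R^V$, vanishing outside $S$, and a random $s\in\{-1,1\}^V$, such that
\begin{align}
\eta_v\E[s_vZ_v]&\ge\frac R{4T}\quad\text{for every }v\in S,\label{eq:gain}\\
\E\bar P(\alpha Z)&\le\frac{5\alpha^2R|S|}{2\eps T}\quad\text{for every }\alpha\in\R,\label{eq:second}\\
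\E|\partial s|\le\frac{\sqrt{2R|S||E|}}T,&\qquad
\E\sum_{xy\in\partial s}(|Z_x|+|Z_y|)\le\frac{10\sqrt{2R|S||E|}}T.\label{eq:cost}
\end{align}
\end{lem}

\begin{proof}
\emph{Frequency bands.} Let $\mathbf G=(L+\mu I)^{-1}$ and let $\Gamma$ be its principal submatrix on $S$. The eigenvalues of $\Gamma$ lie in $(0,1/\mu]$. For $k\in\Z$, let $\Pi_k$ be the spectral projection of $\Gamma$ for the interval $(4^{k-1},4^k]$. Only finitely many $\Pi_k$ are nonzero. For $v\in S$ define
\[
p_k(v)=(\Pi_k)_{vv},\qquad\gamma_k(v)=(\Gamma\Pi_k)_{vv},\qquad
\tau_k(v)^2=\sum_{j\le k}(\Gamma^2\Pi_j)_{vv}.
\]
Suppressing $v$, we have
\[
\sum_kp_k=1,\qquad\sum_k\gamma_k=g_\mu(v),\qquad4^{k-1}p_k\le\gamma_k\le4^kp_k,
\]
and also $\tau_k^2\le\sum_{j\le k}4^j\gamma_j$ and $\tau_k\le1/\mu=T/3$. It follows that $\sum_k4^kp_k\le8R$ and $\sum_k4^{-k}\tau_k^2\le8R/3$.

Let $\mathcal I=\{k:4^k>R/2\}$. Then $\sum_{k\notin\mathcal I}\gamma_k\le R/2$ and $\sum_{k\in\mathcal I}4^{-k}\le8/(3R)$. Using the Cauchy--Schwarz inequality and $8/\sqrt3<5$, we obtain
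\begin{equation}\label{eq:bands}
\sum_{k\in\mathcal I}\gamma_k\ge\frac R2,\qquad
\sum_k\tau_k\sqrt{p_k}\le5R,\qquad
\sum_{k\in\mathcal I}\sqrt{p_k}\le5 .
\end{equation}

\emph{Construction.} Let $\xi$ be a standard Gaussian vector in $\R^S$, extended by zero to $V$. Let $\Theta$ be independent of $\xi$ and uniform on $[0,2T)$. The vectors $\xi^k=\Pi_k\xi$ are independent. Let $\theta$ be the function of period $2T$ that equals $1$ on $[0,T)$ and $-1$ on $[-T,0)$. Put
\[
f=\mathbf G\xi,\qquad s_v=\theta(\Theta+f_v)\quad(v\in V).
\]
On $S$ we have $f=\sum_k\Gamma\xi^k$. For $v\in S$ define
\[
y_v^k=\Theta+\sum_{j>k}(\Gamma\xi^j)_v,\qquad
\chi_v^k=\mathbf 1\{\operatorname{dist}(y_v^k,2T\Z)<\tau_k(v)\},\qquad
Z_v=\eta_v\sum_{k\in\mathcal I}\chi_v^k\xi_v^k .
\]
Thus band $k$ contributes to $Z_v$ only when the bands above it have left the sign $s_v$ undecided. Modulo $2T$, each $y_v^k$ is uniform and independent of $\xi$. In particular, $\E\chi_v^k=\tau_k(v)/T$.

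\emph{Proof of \eqref{eq:gain}.} Fix $v$ and $k$, and write $\tau=\tau_k(v)$ and $\zeta=\sum_{j\le k}(\Gamma\xi^j)_v$. We claim that
\begin{equation}\label{eq:oneband}
\E[s_v\chi_v^k\xi_v^k]\ge\gamma_k(v)/(2T).
\end{equation}
If $\tau=0$, both sides vanish. Otherwise $\zeta$ has law $N(0,\tau^2)$, its covariance with $\xi_v^k$ is $\gamma_k(v)$, and $s_v=\theta(y_v^k+\zeta)$. Let $\psi(x)=\int_{x-\tau}^{x+\tau}\theta(y)\,dy$. Averaging over $y_v^k$ and then using Gaussian integration by parts,
\[
\E[s_v\chi_v^k\xi_v^k]=\frac1{2T}\E[\xi_v^k\psi(\zeta)]=\frac{\gamma_k(v)}{2T}\,\E\psi'(\zeta).
\]
Since $3\tau\le T$, the derivative $\psi'(x)=\theta(x+\tau)-\theta(x-\tau)$ equals $2$ for $|x|<\tau$ and $0$ for $\tau<|x|<2\tau$. Elsewhere it is at least $-2$. Therefore $\E\psi'(\zeta)\ge2(0.68-0.05)>1$, which proves \eqref{eq:oneband}. Sum over $k\in\mathcal I$ and use \eqref{eq:bands}.

\emph{Proof of \eqref{eq:second}.} Reveal $\Theta$, and then the vectors $\xi^k$ in decreasing order of $k$. The diagonal matrix $B_k$ with entries $\eta_v\chi_v^k$ is known before $\xi^k$ is revealed, and $\alpha Z=\sum_{k\in\mathcal I}\alpha B_k\xi^k$. Given the past, the $k$th summand is a centered Gaussian vector with covariance $\Sigma_k=\alpha^2B_k\Pi_kB_k$. Since $B_k$ is a contraction and $\Pi_k$ is an orthogonal projection,
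\[
|\Sigma_ke_v|\le\alpha^2\chi_v^k|\Pi_ke_v|=\alpha^2\chi_v^k\sqrt{p_k(v)} .
\]
Apply Lemma \ref{lem:smooth} conditionally at each step, starting from $\bar P(0)=0$. This gives
\[
\E\bar P(\alpha Z)\le\frac{\alpha^2}{2\eps T}\sum_{v\in S}\sum_{k\in\mathcal I}\tau_k(v)\sqrt{p_k(v)},
\]
and \eqref{eq:second} follows from \eqref{eq:bands}.

\emph{Proof of \eqref{eq:cost}.} The function $\theta$ changes sign twice per period, so
\[
\Prob(s_x\ne s_y\,|\,\xi)\le|f_x-f_y|/T .
\]
Because $\mathbf GL\mathbf G=\mathbf G-\mu\mathbf G^2$,
\[
\E\sum_{xy\in E}(f_x-f_y)^2=\sum_{v\in S}(\mathbf GL\mathbf G)_{vv}\le2R|S| .
\]
Hence $\sum_{xy\in E}\|f_x-f_y\|_{L^2}\le\sqrt{2R|S||E|}$, which gives the first bound. For $v\in S$ we have $|Z_v|\le\sum_{k\in\mathcal I}|\xi_v^k|$. The right side is a function of $\xi$ alone, and its $L^2$ norm is at most $5$ by \eqref{eq:bands}. The second bound now follows by conditioning on $\xi$ and using the Cauchy--Schwarz inequality on each edge.
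\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r\in(0,1]$, and let $S$ be as in Lemma \ref{lem:field}, with $R\ge1$. Choose $\eta$ so that $\eta_va_v=|a_v|$. Lemma \ref{lem:patch} holds for all $z$ and $s$, so we may insert the random pair $(r\eps Z,s)$ and take expectations. By \eqref{eq:gain}--\eqref{eq:cost},
\[
\frac{r\eps R}{4T}\sum_{v\in S}|a_v|\le\frac{5r^2\eps R|S|}T+2\delta n+\frac4T(J+2b+10\eps)\sqrt{2R|S||E|}.
\]
We have $T\delta=3\eps$, $J+2b+10\eps\le10K\eps$ and $|S||E|\le Dn^2$. Therefore
\[
\sum_{v\in S}|a_v|\le20r|S|+\frac nr\Big(\frac{24}R+160K\sqrt{\frac{2D}R}\Big)
\le20r|S|+\frac{251Kn}r\sqrt{\frac DR}.
\]
Apply this with $2^jR$ in place of $R$ to the disjoint sets $\{v:2^jR\le g_\mu(v)<2^{j+1}R\}$, $j\ge0$, and sum. With $x=(K^2D/R)^{1/4}$, the result is
\[
\frac1n\sum_{v:\,g_\mu(v)\ge R}|a_v|\le20r+\frac{860x^2}r .
\]
If $6x\le1$, take $r=6x$, and the right side is below $300x$. If $6x>1$, the theorem follows from $|a_v|\le2$.
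\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:round}]
(a) The fields $h+t\mathbf 1$ satisfy Assumption \ref{ass:dis} with $b+t_0$ in place of $b$; define $K$ accordingly. By \eqref{eq:perturb}, the Gibbs measures at $t$ and $t'$ are both $2|t-t'|$-equilibria for these fields. Let $\pi(R,\mu)$ be the supremum over the family of the fraction of vertices with $g_\mu<R$, and let $\bar D$ be the supremum of $D$. By Theorem \ref{thm:main} we may take
\[
\omega(x)=\inf_{R\ge1}\big\{2\pi(R,2x/\eps)+300(K^2\bar D/R)^{1/4}\big\}.
\]
The derivative of $n^{-1}\E P(h+t\mathbf 1)$ is $n^{-1}\sum_vm_v(t)$. These derivatives are bounded and equicontinuous on compact intervals, so the last claim follows from the Arzel\`a--Ascoli theorem.

(b) Fix $R$ and $\lambda>0$. By recurrence there are a radius $\ell$ and a mass $\mu>0$ such that, with probability greater than $1-\lambda$, the limit graph admits a test function supported within distance $\ell$ of the root for which the expression in \eqref{eq:green} is at most $1/R$. This event is determined by the ball of radius $\ell+1$. So in all but finitely many graphs of the sequence, the fraction of vertices with $g_\mu<R$ is at most $\lambda$. The remaining graphs are handled by decreasing $\mu$, since $g_\mu$ increases as $\mu$ decreases and $g_\mu\ge1/(\mu n)$.

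If the graphs of degree at most $\Delta$ with a fixed excluded minor did not form a recurrent family, there would be $R$, $\lambda>0$, masses $\mu_i\to0$, and graphs in this class in which $g_{\mu_i}<R$ on a fraction at least $2\lambda$ of the vertices. A subsequence converges locally, and its limit is recurrent by Lee's theorem. This contradicts the previous paragraph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:planar}]
We use the following estimate of Gurel-Gurevich and Nachmias (2013); see also Nachmias (2020, Chapter 5). There is $C=C(\Delta)$ such that, in every finite connected simple planar graph of degree at most $\Delta$ and for every $k\ge2$, all but a fraction $Ck^{-1/3}\log k$ of the vertices $v$ lie in a set $B$ with $|B|\le Ck$ for which the effective resistance between $v$ and $V\setminus B$ is at least $C^{-1}\log k$. The resistance is infinite if $B=V$.

Apply this to each component. For such a vertex $v$, insert in \eqref{eq:green} the voltage that equals one at $v$ and zero outside $B$. It takes values in $[0,1]$, so
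\[
1/g_\mu(v)\le C/\log k+C\mu k .
\]
Take $\mu=\delta/\eps$ and $k=\lceil\mu^{-1/2}\rceil$. Then $g_\mu\ge R:=c_\Delta\log(1/\mu)$ outside a fraction $O(\mu^{1/7})$ of the vertices, for some $c_\Delta>0$. If $R\ge1$, Theorem \ref{thm:main} gives the claim. Otherwise it follows from $|a_v|\le2$.
\end{proof}

\section{Proofs for Section \ref{sec:infinite}}

\begin{proof}[Proof of Theorem \ref{thm:unimod}]
On a finite graph the Gibbs state is unique, so we may assume that $G$ is infinite. We write $a_v=\E[\nu(\phi_v)-\nu'(\phi_v)\,|\,G]$.

\emph{Partition into finite cells.} Recurrent unimodular graphs are known to admit partitions into finite cells that cut few edges; we include a short construction. All the randomness in it is independent of $h$ given $G$.

Declare each vertex a seed independently with probability $p$. Let $\pi_x$ be the law of the first seed visited by the random walk from $x$. Give the seeds independent standard exponential variables $\mathcal E_z$, and let $c(x)$ be the seed that minimizes $\mathcal E_z/\pi_x(z)$. This is a standard simultaneous coupling; see Angel and Spinka (2019). The cells are the level sets of $c$. They are finite, as one sees by applying the mass transport principle with each $x$ sending unit mass to $c(x)$.

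Given the graph and the seeds, the probability that $c(x)=c(y)=z$ is at least
\[
\frac{\min\{\pi_x(z),\pi_y(z)\}}{\sum_w\max\{\pi_x(w),\pi_y(w)\}} .
\]
So the probability that $c(x)\ne c(y)$ is at most twice the total variation distance between $\pi_x$ and $\pi_y$. That distance is at most the probability that the walk from $x$ visits a seed before it reaches $y$. By recurrence the walk reaches $y$ in finite time, so the average of this probability over the seeds tends to zero as $p\to0$. Let $d_p$ be the expected number of edges at $o$ that leave the cell of $o$. Since $\E\deg(o)<\infty$, dominated convergence gives $d_p\to0$.

\emph{Estimate in one cell.} Let $Q$ be a cell. On the graph induced by $Q$, keep the internal interactions, and set $\phi_v=0$ at the vertices incident to $\partial Q$. By the DLR equations, the marginals of $\nu$ and $\nu'$ on $Q$ are mixtures of Gibbs measures for perturbations $\Psi$ of this system with
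\[
\|\Psi\|_\infty\le\sum_{xy\in\partial Q}(J+|h_x|+|h_y|).
\]
By \eqref{eq:perturb} they are $\delta_Q$-equilibria, where $\delta_Q=2(J+2b)|\partial Q|/|Q|$.

Fix $\mu>0$ and $R\ge1$. Restricting test functions in \eqref{eq:green} to $Q$ shows that the Green function of the induced graph is at least the Green function $g_\mu$ of $G$. Let $D_Q$ be the value of $D$ for the induced graph. We claim that
\[
\frac1{|Q|}\sum_{v\in Q}|a_v|\le300\Big(\frac{K^2D_Q}R\Big)^{1/4}
+\frac{2\,|\{v\in Q:g_\mu(v)<R\}|}{|Q|}+\frac{2|\partial Q|}{|Q|}+\frac{2\delta_Q}{\eps\mu}.
\]
If $\delta_Q\le\eps\mu$, this is Theorem \ref{thm:main} with $\delta=\eps\mu$, the third term accounting for the vertices incident to $\partial Q$. Otherwise the last term exceeds $2$.

\emph{Averaging.} By the mass transport principle, the average of a nonnegative equivariant function over the cell of $o$ has the same expectation as its value at $o$. Together with Jensen's inequality this gives
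\[
\E|a_o|\le300\Big(\frac{K^2(1+\E\deg(o))}R\Big)^{1/4}+2\Prob(g_\mu(o)<R)
+\Big(2+\frac{4(J+2b)}{\eps\mu}\Big)d_p .
\]
Let $p\to0$, then $\mu\to0$, and then $R\to\infty$. We find that $a_o=0$ almost surely. By unimodularity the same holds at every vertex, which proves (a).

For (b), take the maximal and minimal Gibbs states $\nu^+$ and $\nu^-$. They are equivariant, and by the FKG inequality every Gibbs state lies between them in the stochastic order. Since $\nu^+(\sigma_v)\ge\nu^-(\sigma_v)$, part (a) shows that equality holds at every vertex almost surely. Two stochastically ordered measures with equal one-site marginals coincide.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:sheets}]
Let $\mathbb H=\bigoplus_{j\ge1}\Z/2\Z$, with generators $t_1,t_2,\dots$, and let $\mathbb H_j$ be the subgroup generated by the first $j$ of them. The vertex set is $\Z^2\times\mathbb H$, the root is the identity, and each sheet $\Z^2\times\{t\}$ carries the usual lattice edges. Put $M_j=2^{3^j}$, and let $X_j$ be independent uniform cosets of $M_j\Z^2$ in $\Z^2$. For $x\in X_j$ and $t\in\mathbb H$, join $(x,t)$ to $(x,t+t_j)$ by an edge of level $j$.

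The graph is connected, and the expected degree of the root is $4+\sum_jM_j^{-2}$. Its law is invariant under the translations of the countable group $\Z^2\times\mathbb H$, so it is unimodular.

\emph{Recurrence.} Let $\ell_j=M_{j+1}^{1/2}$. The probability that some $X_i$ with $i>j$ meets the disc of radius $\ell_j$ around the origin is $O(1/M_{j+1})$. Almost surely this happens for only finitely many $j$. For any other $j$, consider
\[
u(x,t)=\Big(1-\frac{\log(1+|x|)}{\log\ell_j}\Big)^+\mathbf 1\{t\in\mathbb H_j\}.
\]
This function is finitely supported, equals one at the root, and varies only along lattice edges. Its energy is $O(2^j/\log\ell_j)$, which tends to zero. So the graph is recurrent.

\emph{Boundaries.} Fix $j$ and delete the edges of level above $j$, which can only decrease boundaries. Suppose first that $A$ lies in one component, which consists of $2^j$ sheets, and let $A_t\subset\Z^2$ be its sections.

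For $i\le j$, tile $\Z^2$ by squares of side $M_i$. The copies of one square in the sheets $t$ and $t+t_i$ together form a connected subgraph. If $A_t$ and $A_{t+t_i}$ differ in that square, this subgraph contains an edge of $\partial A$. Hence any two sections differ in at most $jM_j^2|\partial A|$ points.

Consequently, either $jM_j^2|\partial A|\ge2^{-j-1}|A|$, or every section has at least $2^{-j-1}|A|$ points. In the second case the isoperimetric inequality of $\Z^2$ gives $|\partial A|\ge2^j\cdot4(2^{-j-1}|A|)^{1/2}$. In both cases, for some $c_j>0$,
\[
|\partial A|\ge\min\{c_j|A|,\;2^{j/2}|A|^{1/2}\}.
\]
The right side is subadditive in $|A|$, so the bound extends to sets that meet several components. Since $j$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:layers}]
For $k\ge1$ let $w_k=\lceil k\log(k+2)\rceil$. Take expanders $L_k$ on $w_k$ vertices, with uniformly bounded degrees, such that every $B\subset L_k$ has at least $c\min\{|B|,|L_k\setminus B|\}$ boundary edges within $L_k$, where $c>0$ is fixed. Join $L_k$ to $L_{k+1}$ by a matching of $w_k$ edges. These matchings are disjoint cutsets and $\sum_k1/w_k=\infty$. So the graph is recurrent by the Nash-Williams criterion.

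To prove order we use the field-flipping Peierls argument of Ding and Zhuang (2024). Fix $o\in L_1$, put $I_k=L_1\cup\dots\cup L_k$ and $I_0=\emptyset$, and impose plus boundary conditions outside $I_N$. Let $P$ now denote the free energy of this system. The constants $C$ below do not depend on $N$, $\beta$ or $\eps$.

If $\sigma_o=-1$, let $A(\sigma)$ be the minus cluster of $o$ together with the finite components of its complement. Then $o\in A(\sigma)\subset I_N$, the set $A(\sigma)$ and its complement are connected, and the spins disagree across every edge of $\partial A(\sigma)$. Let $\mathcal A_m$ be the collection of possible sets $A(\sigma)$ with $m$ boundary edges.

\emph{Coarse graining.} For $A\in\mathcal A_m$, let $A_0$ be the union of the layers in which $A$ has a strict majority. By expansion, $|A\triangle A_0|\le Cm$, and so $|\partial A_0|\le Cm$. Thus $A_0$ is the symmetric difference of sets $I_k$, taken over a collection of indices with $\sum w_k\le Cm$. All these indices are at most $k_m:=Cm/\log(m+2)$.

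Since $A$ and its complement are connected, every component of $A\triangle A_0$ contains $o$ or an endpoint of an edge of $\partial A_0$. Exploring outward from these vertices determines $A$ by at most $Cm$ binary answers. Hence each $A_0$ comes from at most $e^{Cm}$ sets $A$.

For $i\ge1$, obtain $A_i$ from $A_0$ by rounding each index down to a multiple of $2^i$. Then $|A_i\triangle A_{i+1}|\le C2^im$, and $A_i=\emptyset$ once $2^i>k_m$. The pair $(A_i,A_{i+1})$ is determined by a partition of an integer not exceeding $Cm/2^i$. It therefore takes at most $\exp(C\sqrt{m/2^i})$ values. In particular, $|\mathcal A_m|\le e^{Cm}$.

\emph{Chaining.} Let $h^A$ be $h$ with its signs reversed on $A$, and let $Y_A=P(h^A)$. Given the fields outside $A\triangle A'$, the difference $Y_A-Y_{A'}$ is an odd function of the remaining fields, with partial derivatives bounded by $2$. By Gaussian concentration, for $u>0$,
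\[
\Prob\big(Y_A-Y_{A'}>\eps\sqrt{8u\,|A\triangle A'|}\big)\le e^{-u}.
\]
Apply this to all pairs $(A,A_0)$ and $(A_i,A_{i+1})$. At each step let $u$ be the logarithm of the number of pairs plus $\lambda\log(m+2)$. Fix $\lambda$ so large that the failure probabilities, summed over all steps and all $m$, total less than $1/10$. Outside the failure event, every $A\in\mathcal A_m$ satisfies
\[
Y_A-Y_\emptyset\le C\eps\Big(m+\sum_{i\ge0:\,2^i\le k_m}\Big[2^im\big(\sqrt{m/2^i}+\log(m+2)\big)\Big]^{1/2}\Big)\le C\eps m .
\]

\emph{Peierls bound.} Reversing both the spins and the fields on $A$ shows that the Gibbs probability of the event $A(\sigma)=A$ is at most $\exp(-2\beta m+\beta(Y_A-Y_\emptyset))$. For small $\eps$, outside the failure event, this is at most $e^{-\beta m}$. For large $\beta$ we have $\sum_me^{(C-\beta)m}<1/10$. So the averaged probability that $\sigma_o=-1$ is at most $1/5$, uniformly in $N$.

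It follows that $\E\nu^+(\sigma_o)\ge3/5$ and, by symmetry, $\E\nu^-(\sigma_o)\le-3/5$. Hence non-uniqueness has positive probability. It is unaffected by changing finitely many fields, so it has probability one.
\end{proof}

\end{document}
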